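# Diffusion selects the Lifshitz–Slyozov–Wagner profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lifshitz–Slyozov–Wagner (LSW) model of Ostwald ripening has a family of self-similar solutions. It has long been expected that a diffusion term in the size variable selects the smooth one. We prove this: every solution of the diffusive LSW equation whose initial data have bounded support converges, after rescaling, to the smooth profile. For the model without diffusion, we prove global convergence to that profile for all data in the Gumbel domain of attraction. Among data of bounded support this condition is also necessary.

## 1. Introduction

### The problem

We study
$$
\partial_t f+\partial_x\big[(\theta(t)x^{1/3}-1)f\big]=\partial_x^2\big[D(x)f\big],\qquad x>0,\qquad \int_0^\infty xf\,dx=1. \tag{1.1}
$$
The classical LSW model [LS, W] is the case $D=0$. In the diffusive model we impose $f(0,t)=0$ and take
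$$
D(x)=\varepsilon(\delta+x)^\nu,\qquad \varepsilon,\delta>0,\quad 0\le\nu<2/3. \tag{1.2}
$$
This includes constant diffusion. It also includes the coefficient $\varepsilon(1+x/\varepsilon)^{1/3}$, which Conlon [C] derived from the Becker–Döring equations, following [V1].

The initial datum is a finite measure $\mu$ on $(0,\infty)$ with first moment one. By a *solution* we mean that $f(\cdot,t)$ is the distribution on $(0,\infty)$ of particles that start from $\mu$, obey
$$
dX=(\theta X^{1/3}-1)\,dt+\sqrt{2D(X)}\,dB,
$$
and are absorbed at $0$. Here
$$
\theta=N/M_{1/3},\qquad N(t)=\int f,\qquad M_a(t)=\int x^af,
$$
which enforces conservation of mass. The function $\theta$ is locally bounded on $[0,\infty)$, and continuous in the diffusive case. Global well-posedness is proved in [NP2] for $D=0$, and in [C, Theorem 3.1] for Conlon's coefficient and integrable densities. Our theorems apply to every solution.

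Write $w(x,t)=\int_{(x,\infty)}f$ for the tail. The smooth LSW solution has tail $t^{-1}W_*(x/t)$, where $W_*(x)=n_*E((2x)^{1/3})$ for $x<1/2$, $W_*=0$ otherwise, and
$$
E(\rho)=\exp\Big(-\int_0^\rho\frac{3r^2\,dr}{(1-r)^2(2+r)}\Big)=\frac{e^{-\rho/(1-\rho)}}{(1-\rho)^{5/3}(1+\rho/2)^{4/3}}.
$$
The constant $n_*$ is fixed by $\int W_*=1$.

### Previous results

Lifshitz, Slyozov and Wagner predicted that this profile is universal. For $D=0$, Niethammer and Pego [NP1] showed that it is not: the long-time behaviour depends on the data at the end of their support, and need not be self-similar.

Velázquez [V1], Meerson [M], and Rubinstein and Zaltzman [RZ] argued formally that diffusion restores universality. In their recent paper on electroporation, Niethammer, Pohl and Velázquez [NPV, §1.2] describe the status of the LSW equation with a second-order term as follows: "one expects, even though nothing is rigorously proved, that the only possible limit in self-similar variables is the solution with exponential decay."

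The strongest rigorous results I know are these.

* For diffusive LSW, Conlon [C] proved convergence to classical LSW on finite time intervals as the diffusion vanishes, and a time-averaged upper bound on the coarsening rate.
* For the diffusive Carr–Penrose model, Conlon and Dabkowski [CD2], following [CDW], proved selection for compactly supported data. In that model $x^{1/3}$ is replaced by $x$, so the whole-line Green function is an explicit Gaussian.
* For classical LSW, Niethammer and Velázquez [NV1, NV2] proved stability results under restrictions on the data or the profile. Conlon and Dabkowski [CD1] proved global stability of the *non-smooth* profiles. For data with tails like that of the smooth profile, Conlon and Niethammer [CN] proved global stability in a weak, time-averaged sense.

### New results

**Theorem 1 (selection).** *Assume (1.2), and let $\mu$ have bounded support. Then*
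$$
\sup_{x\ge0}\,|t\,w(tx,t)-W_*(x)|\to0\qquad(t\to\infty), \tag{1.3}
$$
*and $t^2f(tx,t)\to-W_*'(x)$ in $L^1((1+x)dx)$. In particular $tN(t)\to n_*$, and the critical volume satisfies $\theta(t)^{-3}\sim4t/27$.*

There is no smallness or regularity assumption, and convergence is part of the conclusion.

**Theorem 2 (classical LSW).** *Let $D=0$. If $\mu/N(0)$ lies in the Gumbel max-domain of attraction, then (1.3) holds. If $\mu$ has bounded support, the converse is also true.*

The Gumbel condition is recalled in Section 2. It covers tails such as $e^{-x^a}$ and $e^{-(1-x)^{-a}}$ for all $a>0$. The main point of Theorem 2 is global sufficiency; for earlier necessary conditions see [NP1, NV2]. We obtain no rate of convergence, and we do not treat the Becker–Döring system or the electroporation equation of [NPV].

### Method

There are two main ingredients.

1. A linear theorem (Section 5) says that, whatever $\theta$ is, diffusion makes the far tail locally exponential, uniformly in time.
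2. A Liouville theorem (Section 3) says that a long-time limit with this property is the smooth LSW solution.

Section 4 supplies the a priori bounds that connect them.

Several ideas have precedents. Log-concavity was used for the diffusive Carr–Penrose model in [CDW, CD2]. Our Liouville argument is inspired by the reduction to a delay equation in [CD1]. The Schwarzian derivative was used for LSW in [V2].

## 2. Quantiles and flatness

The positive constants $c,C$ may depend on the solution but not on time, and $a\asymp b$ means $cb\le a\le Cb$. Put
$$
L=1/N,\qquad s=\log L,\qquad x(u,t)=\inf\{x\ge0:\ w(x,t)\le e^{-u}\},
$$
$$
\Delta(u,t)=x(u+1,t)-x(u,t).
$$
The mean size $L$ is nondecreasing. The quantile $x(u,t)$ is nondecreasing and left-continuous in $u$, and it is positive exactly when $u>s(t)$. Conservation of mass reads $\int x(u,t)e^{-u}du=1$, and this implies $x(u,t)\le e^u$.

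Let $\Phi_{t,t'}$ be the flow of $\dot x=\theta x^{1/3}-1$, stopped at $0$. It is continuous and nondecreasing. When $D=0$,
$$
x(u,t')=\Phi_{t,t'}(x(u,t))\quad(t\le t'),\qquad\int x(u,t)e^{-u}du=1. \tag{2.1}
$$

Call a sequence of nondecreasing functions $F_n$ **flat** if
$$
\frac{F_n(r)-F_n(0)}{F_n(1)-F_n(0)}\to r\qquad\text{for every }r\in\mathbb R,
$$
with denominators that are eventually positive. By monotonicity, the convergence is locally uniform.

The **Gumbel condition** says that $x(u_n+\cdot,0)$ is flat whenever $u_n\to\infty$. This is de Haan's characterization of that domain of attraction [HF, §1.1], and it is the only form we use.

Flatness is preserved by increasing maps $g_n$ such that $\sup g_n'/\inf g_n'\to1$ on each interval $[F_n(-r),F_n(r)]$. Suppose also that a flat sequence stays on one fixed side of $b_n$, for each $r$ and all large $n$. Then $|F_n(0)-b_n|/(F_n(1)-F_n(0))\to\infty$, so
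$$
\frac{F_n(r)-b_n}{F_n(0)-b_n}\to1. \tag{2.2}
$$
Hence increasing power maps $F\mapsto\pm|F-b_n|^a$ preserve flatness.

We will deduce (1.3) from two properties. The first is uniform flatness.

**(F)** *If $t_n\ge2$ and $u_n-s(t_n)\to\infty$, then $x(u_n+\cdot,t_n)$ is flat.*

Given (F), fix $R\ge1$ so large that $\Delta(u,t)>0$ and
$$
e^{-1/4}\le\frac{\Delta(u+r,t)}{\Delta(u,t)}\le e^{1/4}\qquad(t\ge2,\ u\ge s(t)+R,\ |r|\le1). \tag{2.3}
$$
Since $\Delta(s+R-1,t)\le x(s+R,t)$, summing (2.3) gives $x(s+\xi,t)\le Ce^{\xi/4}x(s+R,t)$ for $\xi\ge0$. We also have $x(s+R,t)\le e^RL$ and $L=\int_0^\infty x(s+\xi,t)e^{-\xi}d\xi$. Therefore, for $t\ge2$,
$$
x(s+R,t)\asymp L,\qquad x(s+\xi,t)\le CLe^{\xi/4},\qquad\theta\asymp L^{-1/3},\qquad M_2\asymp L. \tag{2.4}
$$

Define the relative width $d(t)=\Delta(s(t)+R,t)/L(t)$, so that $0<d\le C$. The second property is a spreading estimate.

**(S)** *For $2\le t\le t'$,*
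$$
d(t')\ge c\,d(t)\Big(\frac{L(t)}{L(t')}\Big)^2\exp\Big(c\,\frac{t'-t}{L(t')}\Big).
$$

By (2.3), enlarging $R$ changes only the constants in (S).

## 3. A Liouville theorem

### A coordinate adapted to the flow

Let $0<x<x_*$ be two trajectories of $\dot x=\theta x^{1/3}-1$. Set
$$
\rho=(x/x_*)^{1/3},\qquad P=\frac1{1-\rho^2},\qquad d\tau=\frac{dt}{x_*},\qquad k=\theta x_*^{1/3},\qquad g=\tfrac23k-1.
$$
From $\frac d{dt}x^{2/3}=\frac23(\theta-x^{-1/3})$ we get $\partial_\tau\log P=\frac23(k-1)-\frac{2}{3\rho(1+\rho)}$. Equivalently,
$$
\partial_\tau P=gP-h(P),\qquad h(P)=\frac{2+\rho}{3\rho(1+\rho)^2}. \tag{3.1}
$$
The unknown mean field now acts only as a dilation.

The function $h$ decreases from $\infty$ to $1/4$ on $(1,\infty)$, and
$$
\psi(P):=-\frac{Ph'(P)}{h(P)}=\frac{1-\rho^2}{\rho}\Big(\frac1{\rho(2+\rho)}+\frac1{1+\rho}\Big)
$$
is positive and **decreasing**. It is a smooth function of $1/P\in[0,1)$ that vanishes at $0$. In particular $|h'|$ is decreasing and is $O(P^{-2})$ at infinity. We also have
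$$
\frac12\int_1^{P}\frac{dP'}{h(P')}=-\log E(\rho),\qquad\int_0^1E\,d\rho=\frac23. \tag{3.2}
$$
The first identity is a substitution. The second follows from $[(1-\rho)^2(2+\rho)E]'=-3E$.

**Lemma 3.1.** *For each $P_0>1$ there is $m>1$ with the following property. Along any three trajectories with $P_0\le P_1<P_2<P_3$, the ratio $(P_3^m-P_2^m)/(P_2^m-P_1^m)$ is nondecreasing in time. For large $P_0$ one can take $m=3/2$.*

*Proof.* It suffices to show that the velocity of $Q=P^m$ is convex in $Q$. Its $Q$-derivative is $mg-(m-1-\psi)h/P$. Applying $P\,d/dP$ gives
$$
\big[(m-1-\psi)(1+\psi)+P\psi'\big]\,h/P.
$$
Both $\psi$ and $P\psi'$ are bounded on $[P_0,\infty)$ and tend to $0$ at infinity. So this expression is positive for the stated choices of $m$. ∎

### The theorem

**Theorem 3.2.** *Let $x(u,t)\ge0$, for $u\in\mathbb R$ and $t>0$, be nondecreasing in $u$ and satisfy (2.1) with a measurable $\theta$ such that $0\le\theta\le Ct^{-1/3}$. Write $\zeta=u-\log t$. Assume:*

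* *(a) $x\le Cte^{\zeta/4}$, and $x=0$ for $\zeta\le-C$;*
* *(b) $\Delta\ge cte^{-\zeta/4}$ for $\zeta\ge R_0$, with some fixed $R_0>0$;*
* *(c) $x(\cdot,t_n)$ is flat whenever $t_n\to0$.*

*Then $x(\cdot,t)$ is the quantile function of the tail $t^{-1}W_*(\cdot/t)$.*

*Proof.* **Step 1: the edge of the support.** By (a), $x(u,t)\to0$ as $t\to0$. Since $\partial_tx^{2/3}\le\frac23\theta$, it follows that $x\le Ct$. Thus $x_*(t)=\sup_ux(u,t)$ is a trajectory, and $x_*\asymp t$. By (b), $x<x_*$.

Use $x_*$ to define $P$ and $\tau$. Then $\tau$ ranges over $\mathbb R$, and $d\tau\asymp dt/t$. Put $R_1=R_0+1$. By (b), $P\ge1+c$ for $\zeta\ge R_1$. On each bounded range of such $\zeta$, (b) also gives
$$
P\asymp1,\qquad P(u+1,\tau)-P(u,\tau)\asymp1, \tag{3.3}
$$
uniformly in time. By (c) and (2.2), every positive power of $P(\cdot,\tau)$ is flat as $\tau\to-\infty$.

**Step 2: growth of $P$.** The region $\zeta\ge R_1$ is invariant when time decreases at fixed $u$. For labels $u_1<u_2<u_3$ in this region, the ratio in Lemma 3.1 tends to $(u_3-u_2)/(u_2-u_1)$ as $\tau\to-\infty$. Hence, for some $m$, the function $P^m$ is convex in $u$ there. Together with (3.3), this shows that $P\to\infty$ as $\zeta\to\infty$, uniformly in time.

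We can therefore repeat the argument with $m=3/2$ on a region $\zeta\ge R_2$. This gives $P\ge c\zeta^{2/3}$, and so
$$
\int_{-\infty}^\tau|h'(P(u,\tau'))|\,d\tau'\le C\qquad(\zeta\ge R_1). \tag{3.4}
$$
In particular, this integral is finite whenever $x(u,t)>0$.

**Step 3: the amplitude.** Let $\lambda>0$ solve $\partial_\tau\lambda=g\lambda$. For two surviving labels $u_1<u_2$, (3.1) gives
$$
\partial_\tau\log\frac{P_2-P_1}{\lambda}=\frac{h(P_1)-h(P_2)}{P_2-P_1}\in\big[0,|h'(P_1)|\big].
$$
By (3.4), $(P_2-P_1)/\lambda$ has a positive limit as $\tau\to-\infty$. By flatness, this limit is a fixed multiple of $u_2-u_1$. Normalize $\lambda$ so that the multiple is one. Then (3.3) and (3.4) give
$$
0<\lambda_-:=\inf\lambda\le\lambda_+:=\sup\lambda<\infty.
$$
Integrating in time and letting $u_2-u_1\to0$, we obtain by dominated convergence
$$
\partial_uP(u,\tau)=\lambda(\tau)\exp\int_{-\infty}^\tau|h'(P(u,\tau'))|\,d\tau'. \tag{3.5}
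$$

Along a trajectory, $q=P/\lambda$ decreases from $+\infty$, with $\partial_\tau\log q=-h/P$. The integral in (3.5) therefore equals
$$
\int_{P/\lambda(\tau)}^\infty\psi(\lambda q)\,\frac{dq}q,
$$
where the $\lambda$ in the integrand is evaluated at the time the trajectory passes $q$. Since $\psi$ decreases and $\int_a^\infty\psi(P)\,dP/P=\log(4h(a))$, we conclude that
$$
4\lambda\,h(\lambda_+P/\lambda)\le\partial_uP\le4\lambda\,h(\lambda_-P/\lambda). \tag{3.6}
$$
Here $\lambda=\lambda(\tau)$, and we set $h=\infty$ on $(0,1]$.

**Step 4: a maximum principle for $\lambda$.** Let $s(t)=\inf\{u:x(u,t)>0\}$. By (a) and (b), $s(t)=\log t+O(1)$. Applying (3.5) at a much earlier time and then (2.1), we see that $x(\cdot,t)$ is continuous at $s(t)$. So $u\mapsto\rho$ is a bijection from $(s,\infty)$ onto $(0,1)$. Write its inverse as $u=s+\xi(\rho,\tau)$.

Differentiating the mass constraint gives $\theta M_{1/3}=N$ for almost every time. This says
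$$
\frac1{k(\tau)}=\int_0^1e^{-\xi(\rho,\tau)}\,d\rho. \tag{3.7}
$$

There are times $\tau_n$, at which (3.7) holds, with $\lambda(\tau_n)\to\lambda_+$ and $\liminf g(\tau_n)\ge0$. Otherwise, for some $\epsilon>0$, we would have $g\le-\epsilon$ almost everywhere on $\{\lambda>\lambda_+-\epsilon\}$, and $\lambda$ would be unbounded backward in time.

At these times, (3.6) and (3.2) give $\limsup\xi(\rho,\tau_n)\le-\log E(\rho)/(2\lambda_+)$. Since $\liminf k(\tau_n)\ge3/2$, (3.7) yields
$$
\int_0^1E^{1/(2\lambda_+)}\,d\rho\le\frac23=\int_0^1E\,d\rho.
$$
Hence $\lambda_+\le1/2$.

Similarly, there are times with $\lambda(\tau_n)\to\lambda_-$ and $\limsup g(\tau_n)\le0$, since otherwise $\lambda$ would tend to $0$ backward in time. The other half of (3.6) then gives $\int_0^1E^{1/(2\lambda_-)}\ge2/3$. Hence $\lambda_-\ge1/2$.

Thus $\lambda\equiv1/2$ and $k=3/2$. Since $\dot x_*=k-1$, we get $x_*=t/2$. Now (3.6) gives $e^{-\xi}=E(\rho)$, and the mass constraint gives $e^{-s}=n_*/t$. ∎

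## 4. Properties (F) and (S) imply convergence

**Theorem 4.1.** *Let $D=0$, or let $D$ be as in (1.2). Every solution with properties (F) and (S) satisfies (1.3).*

We begin with two observations. First, $L(t)\to\infty$, since otherwise (S) would contradict $d\le C$. Second,
$$
\tfrac12M_2'=\theta M_{4/3}-1+\int Df. \tag{4.1}
$$
The bounds (2.4) justify this identity and show that its right side is at most $C$. Since $M_2\asymp L$,
$$
L(t')\le C\big(L(t)+t'-t\big)\qquad(2\le t\le t'). \tag{4.2}
$$

**Lemma 4.2 (compactness).** *Let $\ell_n\to\infty$. Take either $I=[0,K]$ and $t_n\ge2$, or $I=(0,\infty)$ and $t_n=0$. Suppose that $L(t_n+\ell_nt)\asymp\ell_n$ on compact subsets of $I$. Put*
$$
x_n(u,t)=\ell_n^{-1}x(u+\log\ell_n,\,t_n+\ell_nt),\qquad\theta_n(t)=\ell_n^{1/3}\theta(t_n+\ell_nt).
$$
*Along a subsequence, $\theta_n\rightharpoonup\bar\theta$ locally weak-star. For each $t\in I$, the functions $x_n(\cdot,t)$ converge to a nondecreasing, left-continuous function $\bar x(\cdot,t)$ at its continuity points. The pair $(\bar x,\bar\theta)$ satisfies (2.1).*

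*Proof.* By (2.4), locally uniformly in $t$, the functions $\theta_n$ are bounded, $x_n\le Ce^{u/4}$, and $x_n=0$ for $u\le-C$. Extract a subsequence along which $\theta_n$ converges weak-star and $x_n(\cdot,t)$ converges for every rational $t\in I$.

The rescaled particles have drift $\theta_nx^{1/3}-1$ and diffusion coefficient $D(\ell_nx)/\ell_n\le C\ell_n^{-1/3}(1+x)^{2/3}$. If their positions at time $t$ converge to $z\ge0$, then their positions at time $t'$ converge in probability to $\Phi_{t,t'}(z)$, where $\Phi$ is the flow for $\bar\theta$. Away from $0$ this follows from Gronwall's and Doob's inequalities. Near $0$ the drift is at most $-1/2$, so a particle that comes close to $0$ is soon absorbed, with probability tending to one.

Apply this with starting points $x_n(u,t)$, for rational $t$, under the measure $e^{-u}du$. The limit $\Phi_{t,t'}(\bar x(u,t))$ is nondecreasing in $u$, so the quantiles at time $t'$ converge to it at its continuity points. This gives convergence at all times, and the flow relation. The mass constraint passes to the limit by dominated convergence. ∎

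**Lemma 4.3.** *For $t\ge2$ we have $d(t)\ge c$ and $L(t)\asymp t$.*

*Proof.* We first claim that for each $K$ there are $\epsilon>0$ and $T\ge2$ such that
$$
t\ge T,\quad d(t)\le\epsilon\quad\Longrightarrow\quad L(t+KL(t))\le e^{R+1}L(t). \tag{4.3}
$$
Let $t_n\to\infty$ with $d(t_n)\to0$. By (4.2), Lemma 4.2 applies on $[0,K]$ with $\ell_n=L(t_n)$. By (2.3), $\bar x(\cdot,0)$ is constant on $(R,\infty)$. Then $\bar x(\cdot,K)$ is constant there too, and this constant is positive because the mass is one. Thus $x_n(R+1,K)>0$ for large $n$ along the subsequence. This is the conclusion of (4.3), so the claim follows by contradiction.

Choose $K$ so large that (S) and the conclusion of (4.3) together imply $d(t+KL(t))\ge d(t)$. In all cases, (S) and (4.2) give
$$
d(t')\ge c_K\,d(t)\qquad\text{for }t\le t'\le t+KL(t).
$$
Set $t_0=T$ and $t_{j+1}=t_j+KL(t_j)$. By induction, $d(t_j)\ge\min(d(T),c_K\epsilon)$. This bounds $d$ below on $[T,\infty)$, and (S) bounds it below on $[2,T]$.

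With averages taken under $f/N$,
$$
\theta M_{4/3}-1=\frac{\operatorname{Cov}(x,x^{1/3})}{\langle x\rangle\langle x^{1/3}\rangle}.
$$
The covariance is half the average of $(x-x')(x^{1/3}-x'^{1/3})\ge0$ over independent pairs. Pairs with $u<s+R$ and $u'>s+R+1$ contribute at least $cL^{4/3}$, because $d\ge c$. Hence (4.1) gives $M_2'\asymp1$, and so $L\asymp t$. ∎

*Proof of Theorem 4.1.* Let $\ell_n\to\infty$, and apply Lemma 4.2 on $(0,\infty)$. We have $s(\ell_nt)-\log\ell_n=\log t+O(1)$. So (2.3), (2.4) and Lemma 4.3 give hypotheses (a) and (b) of Theorem 3.2, and the bound on $\bar\theta$.

By (F), for every $\epsilon>0$ there is $R_\epsilon$ such that
$$
|x(u+r,t)-x(u,t)-r\Delta(u,t)|\le\epsilon\Delta(u,t)\qquad(t\ge2,\ |r|\le1/\epsilon,\ u\ge s(t)+R_\epsilon).
$$
All these inequalities pass to the limit for almost every $u$, and then for all $u$ by left-continuity. This gives (c). Therefore $\bar x$ is the smooth LSW solution.

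It follows that the rescaled tails converge for every $x>0$. The rescaled moments $M_{1/3,n}(t)$ also converge, locally boundedly in $t$. Thus $N_n=\theta_nM_{1/3,n}$ converges weakly to $n_*/t$. Since $N_n$ is monotone in $t$, it converges pointwise, so the tails converge at $x=0$ as well. Take $t=1$. Monotonicity in $x$ and continuity of $W_*$ give (1.3). ∎

## 5. Diffusion produces (F) and (S)

Throughout this section we assume the hypotheses of Theorem 1.

### 5.1. Additive noise and log-concavity

Put $y=\Gamma(x)=\int_0^x(2D)^{-1/2}$. Then $1+x/\delta=\eta^\kappa$, where $\kappa=2/(2-\nu)\in[1,3/2)$ and $\eta=1+c_0y$. By Itô's formula, $Y=\Gamma(X)$ solves $dY=b(Y,t)dt+dB$, with $b=\theta\phi_1+\phi_2$ and
$$
\phi_1=x^{1/3}\Gamma'(x)=c_1\big(\eta^{3-2\kappa}-\eta^{3-3\kappa}\big)^{1/3},\qquad\phi_2=-c_2\eta^{1-\kappa}-c_3\eta^{-1}.
$$
Here $c_0,c_1,c_2>0$ and $c_3\ge0$.

The sign pattern $(+,-,+)$ of the first three derivatives is preserved by sums and compositions. So $\phi_1$ and $\phi_2$ have this pattern as functions of $y$, and
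$$
b'\ge0,\qquad b''\le0,\qquad b'''\ge0. \tag{5.1}
$$
On bounded time intervals, $b<0$ near $y=0$, and $-C\le b\le C(1+y)^{1/3}$. Differentiating $\phi_1$ also gives
$$
b'\ge\big(\tfrac13-\tfrac\nu2\big)\theta x^{-2/3}. \tag{5.2}
$$

For $p>0$, $y\in\mathbb R$ and $T>0$, let
$$
G(p,y,T)=\mathbb P\big(Y\text{ survives to time }T,\ Y_T>y\mid Y_0=p\big)>0.
$$

**Lemma 5.1.** *The function $G$ is nondecreasing in $p$ and jointly log-concave in $(p,y)$. The same holds for any starting time.*

*Proof.* Solve the equation pathwise. Monotonicity in $p$ is the ODE comparison principle.

Since $b$ is concave, a convex combination of two surviving paths is a positive subsolution for the corresponding combination of initial points and noises. By comparison, the set of triples $(p,y,B)$ for which the path survives and $Y_T>y$ is convex.

Now apply Borell's inequality for Wiener measure [B] to the sections of this set. It states that $\mathbb P(aA+(1-a)A')\ge\mathbb P(A)^a\,\mathbb P(A')^{1-a}$ for open sets $A,A'$ and $0<a<1$. ∎

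### 5.2. The tail of a point source

The next proposition uses no quantitative information about $\theta$.

**Proposition 5.2.** *Suppose that $\mathcal N_n:=G(p_n,0,T_n)/G(p_n,y_n,T_n)\to\infty$. Define $\ell_n>0$ by $G(p_n,y_n-\ell_n,T_n)=e\,G(p_n,y_n,T_n)$. Then*
$$
\frac{G(p_n,y_n+\ell_nz,T_n)}{G(p_n,y_n,T_n)}\to e^{-z}\qquad\text{for all }z\in\mathbb R.
$$

The idea is to follow a window around $y_n$ backward in time. If the curvature of $b$ becomes noticeable before much noise has accumulated, then nearly everything far to the left is absorbed, and $\mathcal N_n$ is bounded. So the noise accumulates first. The tail is then a wide Gaussian average, which is almost log-convex.

*Proof.* **Step 1: moving coordinates.** Fix $n$ and write $T=T_n$. Let $\bar y(t)$ solve $\dot{\bar y}=b(\bar y,t)$ with $\bar y(T)=y_n$. It exists and is positive on $[0,T]$, because $b$ is bounded below and is negative near $0$. Set
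$$
J(t)=\ell_n\exp\Big(-\int_t^Tb'(\bar y(r),r)\,dr\Big),\qquad V(t)=\int_t^TJ^{-2},
$$
$$
W(z,t)=\frac{G(p_n,\bar y(t)+J(t)z,t)}{G(p_n,y_n,T)}.
$$
The process $Z=(Y-\bar y)/J$ solves $dZ=-\beta(Z,t)dt+J^{-1}dB$, where
$$
\beta(z,t)=Jz^2\int_0^1(1-r)\,|b''(\bar y+rJz,t)|\,dr.
$$
By (5.1), $\beta/z^2$ is nonnegative and nonincreasing in $z$. Where $\bar y+Jz>0$, the tail satisfies
$$
W_t=\tfrac12J^{-2}W_{zz}+\beta W_z. \tag{5.3}
$$
Since $W(0,T)=1$ and $W(-1,T)=e$, monotonicity and log-concavity give
$$
W(z,T)\le e^{1+|z|}. \tag{5.4}
$$

Fix a large integer $\sigma$ and put $A=\sigma^2$. Constants $C_\sigma$ below depend only on $\sigma$. If $y_n\le2A\ell_n$, then (5.4) gives $\mathcal N_n\le C_\sigma$. Otherwise, let $t_1\in[0,T)$ be the smallest time such that
$$
V(t_1)\le\sigma,\qquad\bar y\ge2AJ\ \text{ on }[t_1,T],\qquad\int_{t_1}^T\beta(-A,t)\,dt\le\frac1A. \tag{5.5}
$$

**Step 2: comparison with the heat equation.** Run the diffusion associated with (5.3) backward from $(z,T)$:
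$$
\hat Z_t=z+\int_t^T\beta(\hat Z_r,r)\,dr+\mathcal B_{V(t)},
$$
where $\mathcal B$ is a standard Brownian motion. Until $\hat Z$ leaves $[-A,A]$, the process $W(\hat Z_t,t)$ is a bounded martingale as $t$ decreases to $t_1$. This remains true if $t_1=0$, because $W(\cdot,0)$ has only one jump and $\hat Z_0$ has no atoms inside the window.

In the window, $0\le\beta(z,t)\le\beta(-A,t)$. Therefore
$$
0\le\hat Z_t-z-\mathcal B_{V(t)}\le1/A.
$$
Let $\mathcal E$ be the event $\sup_{[0,\sigma]}|\mathcal B|<A/4$. Then
$$
\epsilon_\sigma:=4e^{2+A/2}\,\mathbb P(\mathcal E^c)\le8e^{2+A/2-A^2/(32\sigma)}\to0\qquad(\sigma\to\infty).
$$

Let $|z|\le A/2$ and start $\hat Z$ at $z-1$. The event $\mathcal E\cap\{\mathcal B_{V(t)}\le0\}$ has probability at least $1/4$, and on it $\hat Z_t\le z$. Optional stopping and (5.4) give
$$
W(z,t)\le4e^{2+|z|}\qquad(|z|\le A/2,\ t_1\le t\le T). \tag{5.6}
$$

Define
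$$
H(z)=\mathbb E\,W\big(\max(z+\mathcal B_{V(t_1)},-A/2),\,t_1\big).
$$
Start $\hat Z$ at a point $z$ with $|z|\le A/4$. Stop it at time $t_1$, or as soon as $|\mathcal B|$ reaches $A/4$. By (5.6), the event $\mathcal E^c$ contributes at most $\epsilon_\sigma$, both to the stopped martingale and to $H$. Hence
$$
H(z+1/A)-\epsilon_\sigma\le W(z,T)\le H(z)+\epsilon_\sigma\qquad(|z|\le A/4). \tag{5.7}
$$
The same argument at $z=0$ gives $W(-A/4,t_1)\ge1-\epsilon_\sigma\ge1/2$. Combining this with (5.6) at $z=-A/2$ and with log-concavity, we obtain
$$
W(z,t_1)\le e^{C_\sigma(1+|z|)}\qquad(z\in\mathbb R). \tag{5.8}
$$

**Step 3: if $V(t_1)<\sigma$, then $\mathcal N_n\le C_\sigma$.** By the minimality of $t_1$, there are three cases.

*Case $t_1=0$.* The function $W(\cdot,0)$ takes only the values $0$ and $1/G(p_n,y_n,T)$, and the second value is at least $\mathcal N_n$. At $z=-A/4$ it is positive and bounded by (5.6).

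*Case $\bar y(t_1)=2AJ(t_1)$.* The survival probability decreases in time, so $\mathcal N_n\le W(-2A,t_1)$. Apply (5.8).

*Case $\int_{t_1}^T\beta(-A,t)\,dt=1/A$.* Consider a forward particle with $Z_{t_1}=z_0\le-4A^3$. Suppose that its noise $\int_{t_1}^tJ^{-1}dB$ never exceeds $|z_0|/2$, and let $\tilde Z$ be $Z$ minus this noise. While the particle survives, $\tilde Z$ decreases and $Z\le\tilde Z/2\le-A$. The monotonicity of $\beta/z^2$ then gives
$$
\frac d{dt}\frac1{|\tilde Z|}=-\frac{\beta(Z,t)}{\tilde Z^2}\le-\frac{\beta(-A,t)}{4A^2}.
$$
Survival until $T$ would force $1/|\tilde Z_T|\le0$, which is impossible. The noise has variance at most $\sigma$, so the particle survives with probability at most $e^{-z_0^2/(8\sigma)}$. By (5.8),
$$
\mathcal N_n\le W(-4A^3,t_1)+\sum_{j\ge4A^3}W(-j-1,t_1)\,e^{-j^2/(8\sigma)}\le C_\sigma.
$$

**Step 4: the limit.** Since $\mathcal N_n\to\infty$, we can choose $\sigma_n\to\infty$ so slowly that $t_1$ is defined and $V(t_1)=\sigma_n$. The corresponding function $H_n$ is a Gaussian convolution, so $e^{z^2/(2\sigma_n)}H_n(z)$ is a Laplace transform. By the Cauchy–Schwarz inequality,
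$$
H_n(z)^2\le e^{r^2/\sigma_n}H_n(z-r)H_n(z+r).
$$
The functions $H_n$ are monotone, and they are locally bounded by (5.4) and (5.7). Any subsequential pointwise limit $H_\infty$ is midpoint log-convex and satisfies $H_\infty(0)\ge1$. Hence it is positive, log-convex and continuous.

By (5.7), $H_\infty$ is also the limit of the log-concave functions $W(\cdot,T_n)$. So $\log H_\infty$ is affine, and the normalization gives $H_\infty(z)=e^{-z}$. ∎

### 5.3. General initial data

We must show that different starting points produce the same local decay rate.

**Lemma 5.3.** *For every $a>0$ there is $C_a$ such that $0\le-\partial_p^2\log G(p,y,T)\le C_a$ for all $p\ge2a$, $y\in\mathbb R$ and $T\ge2$.*

*Proof.* For $t\in[0,1]$, let $F(p,t)$ be the probability defining $G$, with the process started at $(p,t)$. It solves $F_t+bF'+\frac12F''=0$. By interior regularity, its spatial derivatives are $C^1$ in time.

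By Lemma 5.1, $\pi=(\log F)'$ and $\chi=-\pi'$ are nonnegative. Differentiating the equation for $\log F$ twice gives
$$
\chi_t+(b+\pi)\chi'+\tfrac12\chi''+2b'\chi-b''\pi=\chi^2. \tag{5.9}
$$
Let $\Theta=(\max_{[0,1]}\theta)\,\phi_1'+\phi_2'$. Then $\Theta\ge0$ and $\Theta'\le b''$, and $\Theta,\Theta',\Theta''$ are bounded on $[a,\infty)$. On $(a,\Lambda)\times[0,1)$ consider the barrier
$$
S=\Theta+C_1+\frac{C_1}{(p-a)^2}+\frac{C_1}{1-t}+\frac{\Lambda}{(\Lambda-p)^2},\qquad C_1\ge1.
$$
Since $\pi$ decreases in $p$, we have $b+\pi\le\Lambda^{1/2}$ on this domain once $\Lambda$ is large, depending on $y$ and $T$.

Substitute $S$ for $\chi$ in the left side of (5.9). We have $\pi(\Theta'-b'')\le0$ and $b\ge-C$. Also $(b+\pi)\,2\Lambda(\Lambda-p)^{-3}\le2S^{3/2}$. The result of the substitution is therefore at most
$$
CS^{3/2}+(4/C_1+3/\Lambda)S^2,
$$
with $C$ independent of $y,T,C_1,\Lambda$. Since $S\ge C_1$, this is less than $S^2$ for a large fixed $C_1$ and all large $\Lambda$.

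The barrier blows up at $t=1$ and at both spatial endpoints. At a latest contact point between $\chi$ and $S$ we would have $\chi_t\le S_t$, $\chi'=S'$ and $\chi''\le S''$, which contradicts (5.9). Hence $\chi<S$. Set $t=0$ and let $\Lambda\to\infty$. ∎

Now regard $\mu$ and $w$ in the variable $y$, with $\mu$ supported in $(0,a_1]$. Let $y(u,t)=\Gamma(x(u,t))$ and $\Delta_y(u,t)=y(u+1,t)-y(u,t)$. Let $\alpha=-\partial_y\log G$ be the hazard rate. By Lemma 5.1 it is nondecreasing in $y$.

Put $w^a=\int_{[a,a_1]}G\,d\mu(p)$. Since $G$ is nondecreasing in $p$,
$$
w^a\le w\le(1+e_a)\,w^a,\qquad e_a=\frac{\mu((0,a))}{\mu([a,a_1])}\to0\quad(a\to0). \tag{5.10}
$$
Fix $a_0$ with $e_{a_0}\le1$.

**Proposition 5.4.** *Property (F) holds. Moreover, for each $a\in(0,a_0]$,*
$$
\Delta_y(u,t)\,\alpha(p,y(u,t),t)\to1\qquad\text{as }u-s(t)\to\infty, \tag{5.11}
$$
*uniformly for $t\ge2$ and $p\in[a,a_1]$.*

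*Proof.* Let $t_n\ge2$ and $u_n-s(t_n)\to\infty$, and put $y_n=y(u_n,t_n)$. By (5.10), $w^{a_0}(y_n,t_n)/w^{a_0}(0,t_n)\to0$. So there are points $p_n\in[a_0,a_1]$ to which Proposition 5.2 applies. Let $\ell_n$ be the resulting scales.

Define $U_n(p,z)$ by subtracting from $-\log G(p,y_n+\ell_nz,t_n)$ the tangent line at $p_n$ of the function $p\mapsto-\log G(p,y_n,t_n)$. Then:

* $U_n$ is convex on $(0,\infty)\times\mathbb R$, by Lemma 5.1;
* $U_n(\cdot,0)$ is locally bounded uniformly in $n$, by Lemma 5.3;
* $U_n(p_n,z)\to z$ locally uniformly, by Proposition 5.2.

For small $\epsilon>0$, every point of a given compact set can be written as
$$
(p,z)=(1-\epsilon)(p',0)+\epsilon\,(p_n,z/\epsilon),
$$
with $p'$ in a fixed compact subset of $(0,\infty)$. So the $U_n$ are locally bounded above. Since $U_n(p_n,0)=0$, they are locally bounded.

Let $U$ be a locally uniform subsequential limit. The same decomposition shows that, for each $p$, the convex function $z\mapsto U(p,z)-z$ is bounded above on $\mathbb R$. Hence it is constant. We conclude that
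$$
G(p,y_n+\ell_nz,t_n)/G(p,y_n,t_n)\to e^{-z}
$$
uniformly for $p\in[a,a_1]$. By convexity in $z$, also $\ell_n\alpha(p,y_n,t_n)\to1$ uniformly for such $p$.

Integrate in $p$, use (5.10), and let $a\to0$. This gives $w(y_n+\ell_nz,t_n)/w(y_n,t_n)\to e^{-z}$. Inverting, we get $(y(u_n+r,t_n)-y_n)/\ell_n\to r$. This proves (5.11) and flatness in the variable $y$. Flatness in $x$ follows from (2.2), because $1+x/\delta=(1+c_0y)^\kappa$. ∎

**Proposition 5.5.** *Property (S) holds.*

*Proof.* The density $\tilde f=-\partial_yw^{a_0}=\int_{[a_0,a_1]}\alpha G\,d\mu$ solves
$$
\tilde f_t=\tfrac12\tilde f''-b\tilde f'-b'\tilde f,\qquad\tilde f(0,t)=0.
$$
Enlarge $R$ so that (2.3) also holds for $\Delta_y$, and so that the product in (5.11) lies in $[\frac12,2]$ for $u\ge s+R$ and $p\in[a_0,a_1]$. Then
$$
\tilde f(y(u,t),t)\asymp e^{-u}/\Delta_y(u,t)\qquad(u\ge s+R).
$$
For $y\le y(s+R,t)$, the monotonicity of $\alpha$ gives $\tilde f\le2N/\Delta_y(s+R,t)$. Using (2.3) and (2.4), we obtain
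$$
\mathcal M(t):=\max_y\tilde f(y,t)\asymp\frac{N}{\Delta_y(s+R,t)}\asymp\frac{L^{\nu/2-2}}{d}.
$$
The same bounds show that the maximum is attained only at interior points with $u\le s+C$. There $x\le CL$, so (5.2) gives $b'\ge c/L$.

Evaluating the equation at a maximum point gives $\mathcal M'\le-c\mathcal M/L$ almost everywhere. Hence $\mathcal M(t')\le\mathcal M(t)\exp(-c(t'-t)/L(t'))$, which implies (S). ∎

### 5.4. Proof of Theorem 1

Propositions 5.4 and 5.5 and Theorem 4.1 give (1.3). The asymptotics of $N$ and $\theta$ follow from (1.3) and (2.4).

It remains to prove convergence of the densities. The part of $f$ that starts from $[a,a_1]$ is
$$
f^a(x,t)=\int_{[a,a_1]}\Gamma'(x)\,\alpha(p,\Gamma(x),t)\,G(p,\Gamma(x),t)\,d\mu(p).
$$
Let $x/t$ range over a compact subinterval of $(0,1/2)$, with $t$ large. By (1.3), $x\le x(s+R',t)$ for some fixed large $R'$. Hence (5.11), (2.3) and Lemma 4.3 give $\alpha\le Ct^{\nu/2-1}$. Also $\Gamma'\le Ct^{-\nu/2}$ and $\int G(p,0,t)\,d\mu\le C/t$.

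Each of the three factors in the integrand is monotone in $x$. So the functions $t^2f^a(t\,\cdot,t)$ are bounded in $BV$ on the subinterval. By (5.10), the rescaled remainder $f-f^a$ has $L^1$ norm at most $Ce_a$.

Thus $t^2f(t\,\cdot,t)$ is precompact in $L^1_{\rm loc}(0,1/2)$ as $t\to\infty$, and (1.3) identifies the limit as $-W_*'$. The integrals against $1+x$ converge as well. Since the densities are nonnegative, convergence in $L^1((1+x)dx)$ follows. ∎

## 6. Proof of Theorem 2

### Sufficiency

We check (F) and (S), and then apply Theorem 4.1. Let $v=\theta x^{1/3}-1$.

The map $\Phi=\Phi_{0,t}$ is positive exactly on a half-line $(x_d(t),\infty)$. There $\Phi'=\exp\int_0^tv_x$ is decreasing. Its Schwarzian derivative is
$$
\frac{\Phi'''}{\Phi'}-\frac32\Big(\frac{\Phi''}{\Phi'}\Big)^2=\int_0^tv_{xxx}(\Phi_{0,r},r)\,(\Phi_{0,r}')^2\,dr\ge0.
$$
Hence $(\Phi')^{-1/2}$ is positive, increasing and concave. This gives
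$$
1\le\frac{\Phi'(x)}{\Phi'(x')}\le\Big(\frac{x'-x_d}{x-x_d}\Big)^2\qquad(x_d<x<x'). \tag{6.1}
$$
Suppose that $u_n-s(t_n)\to\infty$. Then $x(u_n+\cdot,0)$ is flat by the Gumbel condition, and at each $r$ it eventually exceeds $x_d(t_n)$. By (2.2) and (6.1), its image under $\Phi_{0,t_n}$ is flat. This proves (F).

For (S), fix $u=s(t')+R$. On $[t,t']$ we have $x(u+1,\cdot)\le e^{u+1}\le CL(t')$ and $\theta\ge cL(t')^{-1/3}$. The logarithmic growth rate of $\Delta(u,\cdot)$ is therefore at least
$$
\tfrac13\theta\,x(u+1,\cdot)^{-2/3}\ge c/L(t').
$$
By (2.3), $\Delta(u,t)\ge c\,(L(t)/L(t'))^{1/4}\,\Delta(s(t)+R,t)$. These two bounds give (S).

### Necessity for bounded support

Assume (1.3), and let $x_*(t)$ be the trajectory of the right end of the support. From (1.3) we get $\theta\le Ct^{-1/3}$, and so $x_*\le C(1+t)$. Every label $u$ is eventually absorbed, while $x_*$ is not. Hence $x<x_*$, and we can define $P$ as in Section 3.

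The quantile function of $W_*$ is flat at infinity. Indeed, for that profile $\partial_uP=2h(P)\to1/2$, and (2.2) transfers flatness from $P$ to $x$. Also, (1.3) gives $s(t)=\log(t/n_*)+o(1)$. Given $u_n\to\infty$, we can therefore choose $t_n\to\infty$, with $u_n-s(t_n)\to\infty$ so slowly that $x(u_n+\cdot,t_n)$ is flat.

There is $c>0$ such that, for each $r$ and all large $n$, the trajectory with label $u_n+r$ satisfies $P\ge1+c$ on $[0,t_n]$. At large times this follows from $x(s(t)+1,t)\ge ct$. At bounded times it follows because $x(u,t)\to x_*(t)$ as $u\to\infty$. Take $m$ from Lemma 3.1 and put $Q=P^m$. By (2.2), $Q$ is also flat at the times $t_n$.

Consider three labels $u_n+r_i$ with $r_1<r_2<r_3$. The ratio $(x_3-x_2)/(x_2-x_1)$ is nonincreasing in time, because $v$ is concave. The corresponding ratio for $Q$ is nondecreasing. Therefore, at time $0$,
$$
\limsup_n\frac{Q_3-Q_2}{Q_2-Q_1}\le\frac{r_3-r_2}{r_2-r_1}\le\liminf_n\frac{x_3-x_2}{x_2-x_1}. \tag{6.2}
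$$
Since $Q_1>0$, letting $r_1\to-\infty$ shows that $Q_3/Q_2\to1$ for all $r_2<r_3$.

Now $dQ/dx$ is a constant multiple of $P^{m+1}x^{-1/3}$, so it varies by a factor $1+o(1)$ over bounded ranges of $r$. The two outer ratios in (6.2) are thus asymptotically equal, and both converge to the middle one. Hence $x(u_n+\cdot,0)$ is flat, which is the Gumbel condition. ∎

## References

[B] C. Borell, *Convex measures on locally convex spaces*, Ark. Mat. 12 (1974).

[C] J. G. Conlon, *On a diffusive version of the Lifschitz–Slyozov–Wagner equation*, arXiv:0911.4934.

[CD1] J. G. Conlon, M. Dabkowski, *On global asymptotic stability for the LSW model with subcritical initial data*, arXiv:1810.09196.

[CD2] J. G. Conlon, M. Dabkowski, *On global asymptotic stability for the diffusive Carr–Penrose model*, arXiv:2202.13988.

[CDW] J. G. Conlon, M. Dabkowski, J. Wu, *On large time behavior and selection principle for a diffusive Carr–Penrose model*, arXiv:1411.2007.

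[CN] J. G. Conlon, B. Niethammer, *On global stability for Lifschitz–Slyozov–Wagner like equations*, arXiv:1112.0588.

[HF] L. de Haan, A. Ferreira, *Extreme Value Theory: An Introduction*, Springer, 2006.

[LS] I. M. Lifshitz, V. V. Slyozov, *The kinetics of precipitation from supersaturated solid solutions*, J. Phys. Chem. Solids 19 (1961).

[M] B. Meerson, *Fluctuations provide strong selection in Ostwald ripening*, arXiv:cond-mat/9804082.

[NP1] B. Niethammer, R. L. Pego, *Non-self-similar behavior in the LSW theory of Ostwald ripening*, J. Stat. Phys. 95 (1999).

[NP2] B. Niethammer, R. L. Pego, *Well-posedness for measure transport in a family of nonlocal domain coarsening models*, Indiana Univ. Math. J. 54 (2005).

[NPV] B. Niethammer, L. Pohl, J. J. L. Velázquez, *Long-time behaviour of a nonlocal model for electroporation*, arXiv:2604.12790.

[NV1] B. Niethammer, J. J. L. Velázquez, *Global stability and bounds for coarsening rates within the LSW mean-field theory*, Comm. Partial Differential Equations 31 (2006).

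[NV2] B. Niethammer, J. J. L. Velázquez, *On the convergence to the smooth self-similar solution in the LSW model*, Indiana Univ. Math. J. 55 (2006).

[RZ] I. Rubinstein, B. Zaltzman, *Diffusional mechanism of strong selection in Ostwald ripening*, Phys. Rev. E 61 (2000).

[V1] J. J. L. Velázquez, *The Becker–Döring equations and the Lifshitz–Slyozov theory of coarsening*, J. Stat. Phys. 92 (1998).

[V2] J. J. L. Velázquez, *On the dynamics of the characteristic curves for the LSW model*, Electron. J. Differential Equations 2006, No. 52.

[W] C. Wagner, *Theorie der Alterung von Niederschlägen durch Umlösen*, Z. Elektrochem. 65 (1961).
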